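\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{pp}{Proposition}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tM}{\tilde{M}}
\newcommand{\dn}{\partial_\nu}

\begin{document}
\title[Lightlike scattering rigidity]{Lightlike Scattering Rigidity for Analytic Spacetimes and for Symbols of Higher Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study what light rays alone reveal about a real-analytic medium, and obtain three results: (i) in a globally hyperbolic spacetime with strictly null-convex timelike boundary, the lightlike scattering relation determines the region that can exchange signals with the boundary, up to a conformal diffeomorphism; (ii) for a strictly hyperbolic operator of any order, the scattering relation of the fastest rays determines the whole principal symbol near a generic convex boundary point, up to a diffeomorphism and a positive factor; (iii) if the rays are non-trapping and no open piece of the boundary is perfectly imaged in the interior, one such point suffices to determine the manifold and the symbol globally. In (i), trapping, conjugate points and topology are unrestricted. In (iii), no causality condition is imposed and the rest of the boundary need not be convex. Results (ii) and (iii) also hold for metrics of every indefinite signature. The main tool is a conformally invariant substitute for the travel time, which allows analytic continuation along rays.
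\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a time-oriented Lorentzian manifold with timelike boundary. A \textit{chord} is a future pointing lightlike geodesic $\gamma:[0,T]\to M$ that meets $\partial M$ transversally at both ends and otherwise lies in the interior $M^\circ$. For a covector $\xi$ at a boundary point, let $\xi'$ be its restriction to $T\partial M$. The \textit{lightlike scattering relation} is
\begin{equation}\label{eq:S}
\cS=\{(\xi(0)',\xi(T)') : \gamma \text{ a chord},\ \xi=\dot\gamma^\flat\}\subset T^*\partial M\times T^*\partial M.
\end{equation}
It describes how the Dirichlet-to-Neumann map of the wave equation moves singularities \cite{SY18}. It depends only on the conformal class of $g$, so it contains neither the boundary metric nor the affine length of a chord.

\begin{problem}[\textbf{Lightlike scattering rigidity}]\label{pb1}
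Suppose two spacetimes have the same boundary and the same lightlike scattering relation. Are they related by a conformal diffeomorphism that fixes the boundary?
\end{problem}

For analytic metrics, Stefanov \cite{Ste25} constructed such a diffeomorphism near a strictly convex boundary point, and left the global problem open.

The question also makes sense when $g^{-1}(\xi,\xi)$ is replaced by the principal symbol of an operator of higher order. We use the following class of symbols.

\begin{df}\label{df:ray}
Let $M$ be an analytic manifold of dimension $n\ge3$, possibly with boundary. A ray structure of order $m\geq 2$ is a pair $(p,\Sigma)$. Here $p$ is a real-analytic function on $T^*M$ that is a homogeneous polynomial of degree $m$ on each fiber, and $\Sigma$ is an open and closed subset of $\{p=0\}\setminus0$. We require one of the following:
\begin{itemize}
\item[(a)] each $\Sigma_x\cup\{0\}$ bounds a convex cone containing no line, and at every $\xi\in\Sigma_x$ we have $\partial_\xi p\ne0$ and $\partial_\xi^2p$ is definite on $T_\xi\Sigma_x/\R\xi$;
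\item[(b)] $p$ is a non-degenerate quadratic form with at least two positive and two negative squares, and $\Sigma$ is its whole null cone.
\end{itemize}
\end{df}

Type (a) includes the future light cone of a spacetime. It also includes the innermost sheet of the characteristic set of any analytic strictly hyperbolic operator, see Lemma \ref{lm:hyp}. This sheet carries the fastest waves.

\textit{Rays} are the integral curves of the Hamilton field $H_p$ in $\Sigma$, and we use the same word for their projections to $M$. Chords and $\cS$ are defined as in \eqref{eq:S}. The structure is \textit{non-trapping} if every maximal ray in $M$ is defined on a compact interval. An \textit{equivalence} is an analytic diffeomorphism $\varphi$ whose cotangent lift satisfies
\[
p_2\circ\varphi_*=\mu\, p_1 \quad\text{for some function } \mu(x)>0,\qquad \varphi_*\Sigma_1=\Sigma_2 .
\]
Equivalences take oriented rays to oriented rays. For spacetimes they are the conformal diffeomorphisms preserving the time orientation.

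\begin{problem}[\textbf{Scattering rigidity for principal symbols}]\label{pb2}
Does $\cS$ determine $(M,p,\Sigma)$ up to an equivalence that fixes the boundary?
\end{problem}

Oksanen, Salo, Stefanov and Uhlmann \cite{OSSU24} recovered the scattering relation of a real principal type operator from its Cauchy data, and raised the question of recovering the coefficients from it. We answer Problem \ref{pb1}, and Problem \ref{pb2} for generic symbols, in the analytic category under the geometric hypotheses below.

\subsection{Main results}
Throughout, $M_1$ and $M_2$ are analytic manifolds with boundary. Their boundaries are identified by an analytic diffeomorphism and both are written $\partial M$. Let $\rho$ be a boundary defining function, positive inside, and let $\dn$ be the derivative in the fibers along $\nu=d\rho$. Then $H_p\rho=\dn p$. A covector in $\Sigma$ over $\partial M$ is \textit{incoming}, \textit{outgoing} or \textit{glancing} according as $\dn p$ is positive, negative or zero. A glancing covector is \textit{strictly convex} if $H_p^2\rho<0$ and $\dn^2p\neq0$ there. The timelike boundary of a spacetime is \textit{strictly null-convex} if all glancing covectors are strictly convex.

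A spacetime with timelike boundary is \textit{globally hyperbolic} if it is causal and its causal diamonds are compact \cite{AFS21}. Its \textit{domain of outer communication} is
\[
D=J^+(\partial M)\cap J^-(\partial M).
\]

\begin{thm}\label{thm:gh}
For $j=1,2$, let $(M_j,g_j)$ be an analytic globally hyperbolic spacetime of dimension $n\ge3$ with strictly null-convex timelike boundary. If $\cS_1=\cS_2$, then there is an analytic conformal diffeomorphism $\varphi:D_1\to D_2$ that preserves the time orientation and is the identity on $\partial M$.
\end{thm}

Nothing is assumed about trapped rays, conjugate points or topology, and $D_j$ may contain points that lie on no chord. For example, the theorem applies to the Kruskal spacetime cut off at a radius beyond the photon sphere, and then $D$ reaches down to the horizons. One cannot replace $D_j$ by $M_j$: if $x\notin J^-(\partial M)$, deleting $J^+(x)$ changes neither the hypotheses nor the data. In the proof we continue a conformal map from the boundary along chords, and then use a minimal counterexample to pass from chords to all causal curves.

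Next we turn to higher order. A genericity condition is now needed, since the fastest rays of a product of two wave operators do not see the slower factor. If $p(x_0,\nu)\ne0$, let $\Delta(\xi')$ be the discriminant of the polynomial $s\mapsto p(x_0,\xi+s\nu)$. It is a form of degree $m(m-1)$ in $\xi'$.

\begin{df}\label{df:adm}
A point $x_0\in\partial M$ with $p(x_0,\nu)\neq0$ is admissible if $m=2$, or if the following hold in the complexified fiber over $x_0$:
\begin{itemize}
\item[(A1)] $\Delta$ is non-zero without repeated factors, and the differentials of $p$ and $\dn p$ are independent at their common zeros other than $0$;
\item[(A2)] $H_p^2\rho\ne0$ at some common zero of $p$, $\dn p$ and $\dn^2p$.
\end{itemize}
\end{df}

These conditions involve only the $1$-jet of $p$ at $x_0$. For $n\geq4$ almost every $1$-jet satisfies them, see Lemma \ref{lm:generic}.

\begin{thm}\label{thm:local}
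Let $(M_j,p_j,\Sigma_j)$, $j=1,2$, be ray structures of order $m$ in dimension $n\ge4$. Let $x_0\in\partial M$ satisfy $p_j(x_0,\nu)\neq0$ for both $j$, and be admissible for $p_1$. Let $\xi_j\in\Sigma_j$ be strictly convex glancing covectors at $x_0$ with a common restriction $\xi_0'$. Suppose $\cS_1$ and $\cS_2$ contain the same pairs with first entry near $\xi_0'$. Then there is an equivalence between neighborhoods of $x_0$ in $M_1$ and $M_2$ that is the identity on $\partial M$.

The same is true for $n=3$, $m=2$, if the hypotheses hold for both glancing directions at $x_0$.
\end{thm}

Thus one sheet of the characteristic set determines all the others, and the symbols are not assumed to agree on the boundary. The Lorentzian case of Theorem \ref{thm:local} is due to \cite{Ste25}. Our last result makes it global without any causality condition.

\begin{df}\label{df:focus}
A point $y\in\partial M$ is a focus if there is a non-empty open set of directions at $y$, all incoming or all outgoing, whose rays pass through one point $z\in M^\circ$. We require that they reach $z$ at a parameter depending continuously on the direction, and do not meet $\partial M$ between $y$ and $z$.
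\end{df}

\begin{thm}\label{thm:nt}
Let $(M_j,p_j,\Sigma_j)$, $j=1,2$, be connected non-trapping ray structures with $\cS_1=\cS_2$. Suppose that the hypotheses of Theorem \ref{thm:local} hold at one boundary point, and that the set of foci of each structure has empty interior in $\partial M$. Then there is an equivalence $\varphi:M_1\to M_2$ that is the identity on $\partial M$.
\end{thm}

The boundary may be disconnected, and may have concave or spacelike parts. Conjugate points are allowed, since only perfect imaging of an open piece of the boundary is excluded. This condition is automatic for strictly convex timelike boundaries (Lemma \ref{lm:nofoci}), and it cannot be dropped in general (Example \ref{ex:foci}).

\subsection{Previous literature}
Vargo \cite{Var09} proved lens rigidity for non-trapping analytic Riemannian manifolds under a mild non-conjugacy condition. Guedes Bonthonneau, Guillarmou and J\'ez\'equel \cite{GGJ22} proved scattering rigidity for analytic manifolds with strictly convex boundary, hyperbolic trapped set and no conjugate points.

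In Lorentzian geometry, lightlike scattering rigidity was studied for stationary metrics in \cite{Ste24} and near the boundary in \cite{Ste25}; see also \cite{PW26} for conformal rigidity from null travel times. Richer data give global results for time-dependent metrics. Broken light rays are used in \cite{Lar15}, and time separations in \cite{LOY16}.

Our starting point is the work of Yi and Zhang \cite{YZ25}. They determine a non-trapping analytic Lorentzian manifold up to isometry from the boundary metric and the scattering relation of causal geodesics near the light cone. The timelike geodesics supply the affine lengths of the lightlike ones. Following Vargo, they then match points with equal affine parameters, and show by analytic continuation along the ray that the match does not depend on the direction \cite[Proposition 3.1]{YZ25}. We use the same scheme. The exit point expansion in Section \ref{sec:local} is modeled on their Appendix B.

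Lightlike data do not give the affine length, and symbols of higher order have no preferred one either. We replace it by the arc length of a curve of subspaces attached to the ray. This curve is known as the Jacobi curve in control theory \cite{AZ02}, and as the curve of tangent spaces to skies in relativity \cite{Low06}. Continuing maps that preserve a field of cones along distinguished curves is also the method of Hwang and Mok \cite{HM01} in complex geometry.

For general Hamiltonians, Eptaminitakis and Stefanov \cite{ES26} showed that scattering data give uniqueness only up to transformations of phase space. Our theorems show that for the polynomial symbols considered here the ambiguity reduces to diffeomorphisms of the base. The boundary jet of a principal symbol is recovered in \cite{OSSU24}, but from the full Cauchy data. The use of irreducibility to pass from one characteristic sheet to the others appears in \cite{dHILV23}. Lemma \ref{lm:bv} adapts the reconstruction of a surface from its silhouette \cite{DAl92,GLSV18}, and Lemma \ref{lm:nf} extends the Cauchy--Kovalevskaya normalization of \cite{Ste25}.

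\subsection{Outline}
Section \ref{sec:prelim} fixes notation and recalls facts about causal curves. Section \ref{sec:cont} develops continuation along rays. Theorems \ref{thm:local}, \ref{thm:gh} and \ref{thm:nt} are proved in Sections \ref{sec:local}, \ref{sec:gh} and \ref{sec:nt}, respectively. Appendix \ref{sec:alg} contains three lemmas on polynomials.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ray structures}
We extend $M$ by an analytic collar to a manifold $\tM$ without boundary, in which $M$ is closed. If the collar is thin enough, $(p,\Sigma)$ extends to a ray structure on $\tM$. The bundle of \textit{directions} $\Omega=\Sigma/\R_+$ has dimension $2n-2$ and compact fibers. Unless stated otherwise, rays have unit speed for an auxiliary analytic Riemannian metric. They are then the orbits of an analytic local flow on $\Omega$. We use two properties.
\begin{itemize}
\item[(R1)] $\Omega_x$ is connected. The map $\xi\mapsto\R\,\partial_\xi p$ is an immersion of $\Omega_x$ in the projective space of $T_x\tM$, and its image lies in no hyperplane.
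\item[(R2)] A covector $\xi'\in T_x^*\partial M$ has at most one incoming lift and at most one outgoing lift to $\Sigma$. If $p(x,\nu)\neq0$ and $\xi'$ has a glancing lift, it has no other lift.
\end{itemize}
In both types $\Omega_x$ is a sphere or a product of spheres of positive dimension, and $\partial^2_\xi p$ has kernel $\R\xi$ on $T_\xi\Sigma_x$. This gives the immersion. A covector annihilating all velocities would lie in each of these kernels, so it is zero. Property (R2) describes how a line meets a strictly convex cone or a quadric.

Replacing $p$ by $-p$ reverses the rays. Each statement below about following rays forward therefore has a backward version.

\subsection{Continuation of germs}
A \textit{germ} will mean a germ of an equivalence between open subsets of $\tM_1$ and $\tM_2$. A \textit{continuation} along a curve $\alpha$ is a family of germs $\varphi_s$ at $\alpha(s)$ that is represented, locally in $s$, by a single map. Its \textit{image} is the curve $\varphi_s(\alpha(s))$. By the identity theorem, a continuation is determined by any one of its germs.

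A continuation along a compact curve is represented by finitely many maps, and the same maps give a continuation along every uniformly close curve. We call this property \textit{stability}.

\subsection{Causal curves}
Causal curves are future pointing and locally Lipschitz. We use the following standard facts. See \cite{One83,Min19} for the first two and \cite{AFS21} for the third.
\begin{itemize}
\item[(C1)] Each point of a spacetime without boundary has a small convex neighborhood with the following properties. The relation $\le$ in it is closed and $\ll$ is open. Distinct points with $x\le y$ fail to satisfy $x\ll y$ exactly when the geodesic joining them is lightlike. Diamonds with tips near the given point are compact and contain no future inextendible ray.
\item[(C2)] In a spacetime without boundary, suppose a causal curve is not a reparameterized ray. Then its endpoints are joined by a timelike curve inside any open neighborhood of it.
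\item[(C3)] In a spacetime with timelike boundary, $\ll$ is open, and $x\ll y\le z$ or $x\le y\ll z$ implies $x\ll z$. If it is globally hyperbolic, it has a smooth function $t$ with timelike gradient, increasing to the future, whose level sets are Cauchy hypersurfaces. The sets $J^+(y)\cap\{t\le T\}$ are then compact, and so is $J^+(E)\cap J^-(E)$ for compact $E$.
\end{itemize}
In the globally hyperbolic case we parameterize causal curves on $[0,1]$ so that $t$ is affine. The increment of $t$ is the \textit{duration}. The causal curves in a compact set, including the constant ones, are then uniformly Lipschitz and form a compact space under uniform convergence. A causal curve that lies in a thin neighborhood of another one and has nearby endpoints is uniformly close to it.

\section{Continuation along rays}\label{sec:cont}

This section has two steps:
\begin{enumerate}
\item We show that a germ continues along a ray for as long as the image ray exists.
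\item We show that corresponding chords end at the same moment of the continuation, unless there is an open set of foci.
\end{enumerate}

\subsection{A substitute for the travel time}

\begin{pp}\label{pp:cont}
Let $\gamma_j:[0,T_j]\to\tM_j$ be rays with $T_j>0$. Let $\varphi$ be a germ at $\gamma_1(0)$ that takes the initial direction of $\gamma_1$ to that of $\gamma_2$. Then there are $s_j\in(0,T_j]$, with $s_1=T_1$ or $s_2=T_2$, such that $\varphi$ continues along $\gamma_1|_{[0,s_1]}$ with image $\gamma_2|_{[0,s_2]}$, up to parameterization.
\end{pp}

\begin{proof}
Let $Q\subset\Omega_1$ be a small analytic hypersurface through the initial direction $q_0$ of $\gamma_1$, transversal to the flow. We identify it with a ball in $\R^{2n-3}$. Let $F_1(q,s)$ be the orbit of $q$, and $F_2(q,s)$ the orbit of $\varphi_*q$. The maps $F_j$ are local diffeomorphisms, so their projections $e_j(q,s)\in\tM_j$ are submersions. Put
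\[
\Lambda_j(q,s)=\{w\in\R^{2n-3}:\ \partial_qe_j(q,s)\,w\in\R\,\partial_se_j(q,s)\}.
\]
This space consists of the infinitesimally close rays that meet the ray $q$ at $e_j(q,s)$. It has dimension $n-2$, depends analytically on $(q,s)$, and is unaffected by reparameterizing the rays.

We claim that $\partial_s\Lambda_j\neq0$ everywhere, as a tangent vector to the Grassmannian. Drop the index and fix $(q,s)$ and $0\ne w\in\Lambda(q,s)$. Choose a curve $(q(r),s(r))$ through $(q,s)$ with $\dot q(0)=w$ on which $e$ is constant. In local coordinates let
\[
x_r(u)=e(q(r),s(r)+u),\qquad J(u)=\partial_rx_r(u)|_{r=0}.
\]
Then $J(0)=0$. The curve $F(q(r),s(r))$ moves with non-zero speed in one fiber of $\Omega$, so $\dot J(0)\notin\R\dot x_0(0)$ by (R1). If $\partial_s\Lambda(q,s)=0$, there are vectors $w+O(u^2)$ in $\Lambda(q,s+u)$. This gives $J(u)\in\R\dot x_0(u)+O(u^2)$, hence $\dot J(0)\in\R\dot x_0(0)$. The contradiction proves the claim.

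Fix an analytic Riemannian metric on the Grassmannian and define
\begin{equation}\label{eq:sigma}
\sigma_j(q,s)=\int_0^s|\partial_u\Lambda_j(q,u)|\,du .
\end{equation}
By the claim, $\sigma_j$ is analytic and $\partial_s\sigma_j>0$. From now on we regard $F_j$ and $e_j$ as analytic functions of $(q,\sigma)$. Near the starting point, $\varphi$ takes the first family of rays to the second, so the two curves of subspaces agree up to parameterization. Hence
\begin{equation}\label{eq:start}
F_2=\varphi_*F_1,\qquad e_2=\varphi\circ e_1\qquad\text{near }(q_0,0).
\end{equation}

Let $L=\min_j\sigma_j(q_0,T_j)$. After shrinking $Q$, both $e_j$ are defined on the connected set $Q\times(-\delta,L+\delta)$ for some $\delta>0$. The analytic subbundles $\ker de_1$ and $\ker de_2$ agree near $(q_0,0)$, so they agree on the whole set. Two submersions with the same kernels have locally the same fibers. Thus for each $\sigma\in[0,L]$ there is a unique germ of an analytic diffeomorphism $\varphi_\sigma$ with
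\begin{equation}\label{eq:match}
e_2=\varphi_\sigma\circ e_1\qquad\text{near }(q_0,\sigma).
\end{equation}
By uniqueness, these germs are represented locally in $\sigma$ by one map, and $\varphi_0=\varphi$.

It remains to see that they are equivalences. The identity $F_2=(\varphi_\sigma)_*F_1$ is analytic. So is the proportionality, on each fiber, of the non-zero polynomials $p_2\circ(\varphi_\sigma)_*$ and $p_1$. Both therefore persist from $\sigma=0$ to $\sigma=L$. The factor of proportionality never vanishes, so it stays positive. Finally, in each fiber $(\varphi_\sigma)_*\Sigma_1$ and $\Sigma_2$ are components of $\{p_2=0\}\setminus0$ that share a direction given by $F_2$. Hence they coincide.
\end{proof}

A \textit{broken ray} is a concatenation of finitely many ray segments, each followed forward.

\begin{lm}\label{lm:limit}
Let $\alpha$ be a broken ray in $\tM_1$, and let $\varphi$ be an equivalence defined near its starting point. Let $K\subset\tM_2$ be a closed set that contains no forward inextendible ray. Suppose $\varphi$ continues, with images in $K$, along a sequence of curves converging uniformly to $\alpha$. Then $\varphi$ continues along $\alpha$ with image in $K$.
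\end{lm}

\begin{proof}
By stability, the image of a continuation along any initial part of $\alpha$ lies in $K$. Suppose the continuation fails on some segment of $\alpha$, and take the first such segment as $\gamma_1$. In Proposition \ref{pp:cont} we then have $s_2=T_2$, however far the corresponding ray $\gamma_2$ is extended. So $K$ contains a forward inextendible ray, a contradiction.
\end{proof}

\subsection{Boundary germs and chords}
A \textit{boundary germ} is a germ at a point of $\partial M$ that is the identity on $\partial M$ and maps $M_1$ into $M_2$. Let $B\subset\partial M$ be the open set of points that carry one.

\begin{lm}\label{lm:bgerm}
There is at most one boundary germ at each point. If an equivalence defined near $y\in\partial M$ gives boundary germs at points $y_l\to y$, then it gives one at $y$.
\end{lm}

\begin{proof}
Two boundary germs at $y$ differ by a self-equivalence $\chi$ of $\tM_1$ that fixes the boundary and its two sides. By (R1) there is a non-glancing direction $q_0$ at $y$. Let $Q$ consist of the nearby directions over $\partial M$. The lift $\chi_*$ preserves $\xi'$ and the sign of $\dn p_1$, so it fixes $Q$ pointwise by (R2). Now \eqref{eq:start} reads $e_1=\chi\circ e_1$. Since $e_1$ is a submersion, $\chi$ is the identity.

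For the second statement, the identity theorem shows that the map fixes $\partial M$ near $y$. It preserves the sides by continuity.
\end{proof}

\begin{pp}\label{pp:chord}
Suppose $\cS_1=\cS_2$ and the foci of each structure have empty interior in $\partial M$. Let $\gamma_1$ be a chord of $M_1$ with one endpoint in $B$. Then the boundary germ there continues along $\gamma_1$, its image is a chord of $M_2$, and the germ at the other endpoint is a boundary germ.
\end{pp}

\begin{proof}
By reversing rays we may assume the boundary germ $\varphi$ is at the initial point. In the proof of Proposition \ref{pp:cont}, let $Q$ consist of the incoming directions near the initial direction $q_0$ of $\gamma_1$. Each $q\in Q$ starts a chord of $M_1$, with endpoint $y(q)$. Since $\varphi_*$ preserves $\xi'$, the equality $\cS_1=\cS_2$ and (R2) show that $\varphi_*q$ starts a chord of $M_2$ with the same endpoint.

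Let $L_j(q)$ be the value of \eqref{eq:sigma} at the end of the chord in $M_j$. It is continuous by transversality. Let $\psi=\varphi_L$ be the last germ in \eqref{eq:match}, where $L=\min_jL_j(q_0)$. For $q$ near $q_0$,
\begin{equation}\label{eq:end}
e_2(q,\sigma)=\psi(e_1(q,\sigma))\qquad\text{at }\sigma=\min_jL_j(q).
\end{equation}

Suppose $L_1<L_2$ at such a $q$, and hence on an open set. For $q$ in this set, \eqref{eq:end} says that the chord of $M_2$ ending at $y(q)$ first passes through the interior point $\psi(y(q))$. The final directions of these chords fill an open subset of $\Omega_2|_{\partial M}$. So the points $y(q)$ form an open set of foci of $M_2$, which is excluded. In the same way, $L_2<L_1$ would give an open set of foci of $M_1$.

Thus $L_1=L_2$ near $q_0$. The continuation covers both chords entirely, and \eqref{eq:end} becomes $\psi(y(q))=y(q)$. The points $y(q)$ fill a neighborhood of $y(q_0)$ in $\partial M$. Both chords arrive from the interior, so $\psi$ is a boundary germ.
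\end{proof}

\begin{lm}\label{lm:nofoci}
Suppose every boundary point carries a glancing covector, and all glancing covectors are strictly convex. If the structure is non-trapping, or comes from a globally hyperbolic spacetime with timelike boundary, then it has no foci.
\end{lm}

\begin{proof}
Let $y,z$ be as in Definition \ref{df:focus}, say with incoming directions. Let $O\subset\Omega_y$ be the set of all incoming directions. Let $E$ be the set of $(\omega,s)\in O\times(0,\infty)$ such that the ray of $\omega$ stays in $M^\circ$ on $(0,s]$ and is at $z$ at time $s$.

Rays have non-zero velocity. By the implicit function theorem applied to one coordinate, $E$ is contained near each of its points in an analytic graph $s=f(\omega)$. Let $E_0$ be the set of points near which $E$ is the whole graph. It is non-empty by assumption and has open projection to $O$. It is closed in $E$ by the identity theorem.

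The projection $E\to O$ is proper. To see this, let $(\omega_l,s_l)\in E$ and $\omega_l\to\omega\in O$. In the non-trapping case the ray of $\omega$ leaves $M$, which bounds $s_l$. In the globally hyperbolic case the segments lie in a compact diamond and have bounded length. A subsequence therefore converges to a ray segment in $M$ from $y$ to $z$. By strict convexity it does not touch $\partial M$ on the way.

It follows that the projection of $E_0$ contains a component of $O$. Since $\Omega_y$ is connected and $O\ne\Omega_y$, this component accumulates at a glancing direction. Incoming rays close to that direction leave $M$ before reaching $z$, a contradiction.
\end{proof}

\section{Determination near the boundary}\label{sec:local}

We prove Theorem \ref{thm:local} in three steps:
\begin{enumerate}
\item The domain of $\cS$ gives the symbol on the boundary, up to a linear map of each fiber.
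\item The exit points show that this map comes from a diffeomorphism preserving the sides of the boundary.
\item In a suitable normal form, the exit points give all normal derivatives.
\end{enumerate}

\subsection{Setup}
Choose analytic coordinates $(x',x_n)$ near $x_0$ in both manifolds, with the same $x'$ on $\partial M$ and with $\rho=x_n$. Then $\dn=\partial/\partial\xi_n$. We are free to replace $p_j$ by an equivalent symbol, through a map fixing the boundary and its sides. If $\{\cdot,\cdot\}'$ is the Poisson bracket in $(x',\xi')$, then
\begin{equation}\label{eq:H2}
H_p^2x_n=\{p,\dn p\}'+\dn p\;\partial_{x_n}\dn p-\partial_{x_n}p\;\dn^2p .
\end{equation}

Let $\xi$ be a strictly convex glancing covector at $x$. Put $\kappa=-H_p^2x_n(x,\xi)>0$ and $v=\partial_{\xi'}p(x,\xi)\neq0$. Let incoming covectors at $x$ tend to $\xi$, and let $\varepsilon$ be the value of $\dn p$ on them. In this section we use the Hamiltonian parameter $s$. For $s=O(\varepsilon)$, Taylor's formula gives
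\begin{equation}\label{eq:h}
x_n(s)=h(s)+o(\varepsilon^2),\qquad h(s)=\varepsilon s-\kappa s^2/2 .
\end{equation}
Since $x_n(s)$ is strictly concave, the ray is a chord. Its exit time and exit point are
\begin{equation}\label{eq:exit}
2\varepsilon/\kappa+o(\varepsilon),\qquad x'+(2\varepsilon/\kappa)\,v+o(\varepsilon).
\end{equation}

Let $G_{j,x}$ be the set of glancing covectors near $\xi_j$ over a boundary point $x$ near $x_0$. Since $\dn^2p_j\ne0$ and $v\neq0$, it is a graph $\xi_n=a_j(x,\xi')$ over a hypersurface $G'_{j,x}\subset T^*_x\partial M$, and it depends analytically on $x$. The projection $\xi\mapsto\xi'$ has a fold along it. By (R2), every lift of a covector near $\xi_0'$ is near $\xi_j$. So near $\xi_0'$ the domain of $\cS_j$ is exactly one side of $G'_{j,x}$. We conclude that $G'_{1,x}=G'_{2,x}=:G'_x$, with the same side.

At a fixed $x$, write $\Delta_j$ for the discriminant of $p_j$, and put
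\[
I_j=(p_j,\dn p_j)\subset\C[\xi],\qquad A_j=\C[\xi]/I_j .
\]
Assume for now $n\ge4$. Then $\Delta_1$ is irreducible for $x$ near $x_0$. For $m=2$ it is a non-degenerate quadratic form in at least three variables. For $m\ge3$ we use Lemma \ref{lm:alg}(c) and the openness of (A1). Lemma \ref{lm:alg}(b) now gives
\begin{equation}\label{eq:null}
\text{every polynomial that vanishes on $G_{1,x}$ belongs to $I_1$.}
\end{equation}

\subsection{The symbol on the boundary}

\begin{lm}\label{lm:bv}
After replacing $p_2$ by an equivalent symbol, there are constants $c,\lambda\in\{1,-1\}$ such that, near $x_0$,
\[
p_2(x',0,\xi',\lambda\xi_n)=c\,p_1(x',0,\xi',\xi_n),\qquad a_2=\lambda a_1\ \text{on }G'_x.
\]
If $m=2$, we may take $\lambda=1$.
\end{lm}

\begin{proof}
It suffices to find a real linear form $\ell=w\cdot\xi'+\lambda\xi_n$ with $\lambda\neq 0$, and a real number $c\neq0$, both analytic in $x$, such that
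\begin{equation}\label{eq:ell}
p_2(\xi',\ell(\xi))=c\,p_1(\xi),\qquad \ell(\xi',a_1)=a_2\ \text{on }G_x'.
\end{equation}
We then pull back by $(x',x_n)\mapsto(x'-x_nw/\lambda,\,x_n/|\lambda|)$ if $\lambda>0$, or by $(x',x_n)\mapsto(x'+x_nw/\lambda,\,x_n/|\lambda|)$ if $\lambda<0$, and divide by $|c|$.

If $m=2$, write $p_j=c_j\big((\xi_n-a_j(\xi'))^2+r_j(\xi')\big)$ with $a_j$ linear. The forms $r_j$ vanish on $G'_x$ and are negative on the same side of it. As $r_1$ is irreducible, $r_2=\lambda^2r_1$ with $\lambda>0$. Take $\ell=a_2+\lambda(\xi_n-a_1)$.

Let $m\ge3$. Consider the product of the distinct irreducible factors of $p_2$, of degree $m'\le m$. Near $\xi_2$ it differs from $p_2$ by a non-vanishing factor, because $\partial_\xi p_2\ne0$. So its discriminant, a non-zero form of degree $m'(m'-1)$, vanishes on $G'_x$. By \eqref{eq:null} and Lemma \ref{lm:alg}(a) it is divisible by $\Delta_1$. Hence $m'=m$, and $\Delta_2$ is a non-zero multiple of $\Delta_1$.

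By Lemma \ref{lm:alg}(a), both $A_j$ are subrings of the fraction field of $\C[\xi']/(\Delta_1)$, and are integral over that ring. The ring $A_1$ is integrally closed, so $A_2\subset A_1$. The class of $\xi_n$ in $A_2$ is a quotient $u_1/u_0$ of forms in $\xi'$ with $\deg u_1=\deg u_0+1$ and $\Delta_1\nmid u_0$. In $A_1$ it is therefore the class of a linear form $\ell=w\cdot\xi'+\lambda\xi_n$. On the dense subset of $G_x'$ where $u_0\ne0$ we have $\ell(\xi',a_1)=u_1/u_0=a_2$. This gives the second identity in \eqref{eq:ell}.

The ideals $I_j$ contain no non-zero linear form, as $m\geq 3$. By \eqref{eq:null}, the set $G_{1,x}$ thus spans $\R^n$. So the identity just proved determines $\ell$, and shows that it is real and analytic in $x$. Also $\lambda\neq0$, since otherwise $\xi_n-w\cdot\xi'\in I_2$.

Put $\hat p(\xi)=p_2(\xi',\ell(\xi))$. The inclusion $A_2\subset A_1$ shows that $\hat p$ and $\dn\hat p$ lie in $I_1$. Comparing degrees gives $\dn\hat p=c\,\dn p_1$, with $c$ real, non-zero and analytic in $x$. Then $\hat p-cp_1$ lies in $I_1\cap\C[\xi']=(\Delta_1)$. Its degree is $m<m(m-1)$, so it is zero.
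\end{proof}

\begin{lm}\label{lm:sign}
In Lemma \ref{lm:bv} we have $c=\lambda=1$.
\end{lm}

\begin{proof}
Fix $\xi\in G_{1,x}$ and put $R\xi=(\xi',\lambda\xi_n)$. Let covectors in the domain of $\cS_j$ over $x$ tend to $\xi'$. At the two nearby roots of $p_1$, the values of $\dn p_1$ have ratio tending to $-1$. Hence the parameters in \eqref{eq:exit} satisfy $\varepsilon_2/\varepsilon_1\to1$. Also $v_2=cv_1$. Since the exit points agree, $v_1/\kappa_1=cv_1/\kappa_2$. Therefore $c=1$ and $\kappa_1=\kappa_2$.

By \eqref{eq:null}, the polynomial
\[
P(\xi)=H_{p_1}^2x_n(x_0,\xi)-H_{p_2}^2x_n(x_0,R\xi)
\]
now belongs to $I_1$. Suppose $\lambda=-1$, so that $m\ge3$. Let $\zeta$ be the covector given by (A2). Only the first term of \eqref{eq:H2} survives at $\zeta$ for $p_1$, and at $R\zeta$ for $p_2$. That term changes sign under the reflection $R$. So $P(\zeta)=2H^2_{p_1}x_n(x_0,\zeta)\ne0$, which contradicts $P\in I_1$.
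\end{proof}

\subsection{The normal derivatives}
We now have $p_1=p_2$ over the boundary. For a boundary point $x$ near $x_0$, let $V_x$ be the real span of $p_1$ and $\xi_1\dn p_1,\dots,\xi_n\dn p_1$ at $x$. This is the space of real forms of degree $m$ in $I_1$. It has dimension $n+1$ because $\Delta_1\neq0$. Fix a complement $W$ of $V_{x_0}$ among the real forms of degree $m$. Then $V_x\cap W=0$ for $x$ near $x_0$. Put $p_0=p_1(x_0,\cdot)$.

\begin{lm}\label{lm:nf}
After replacing both symbols by equivalent ones, we have $p_j(x,\cdot)\in p_0+W$ for all $x$ near $x_0$, and still $p_1=p_2$ over the boundary.
\end{lm}

\begin{proof}
Write an $n\times n$ matrix as $(Y,w)$, where $w$ is its last column. Consider the condition
\[
\mu\,p_j\big(z,(Y,w)^{-T}\xi\big)\in p_0+W .
\]
It holds when $z=x_0$, $(Y,w)$ is the identity, and $\mu=1$. There the derivative of the left side in $(w,\mu)$ is $\delta\mu\,p_0-(\delta w\cdot\xi)\dn p_0$, an isomorphism onto $V_{x_0}$. So the condition is solved by analytic functions $w=w_j(z,Y)$ and $\mu=\mu_j(z,Y)$. The Cauchy--Kovalevskaya theorem gives an analytic solution of
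\[
\partial_{x_n}\psi_j=w_j(\psi_j,\partial_{x'}\psi_j),\qquad\psi_j(x',0)=(x',0).
\]
Its differential at $x_0$ is the identity. Replace $p_j$ by $\mu_j\psi_j^*p_j$. For $z\in\partial M$ the functions $w_j,\mu_j$ do not depend on $j$, so the new symbols agree over the boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Suppose $p_2-p_1=x_n^kf$, where $k\ge1$ and $f$ is analytic with values in $W$. We show that $f(x,\xi)=0$ for every boundary point $x$ near $x_0$ and every $\xi\in G_{1,x}$. Then \eqref{eq:null} gives $f(x,\cdot)\in V_x\cap W=0$, and $k$ can be increased by one.

We use the notation of \eqref{eq:h} and \eqref{eq:exit}. The two chords now start from the same covector, and \eqref{eq:exit} gives $\kappa_1=\kappa_2=\kappa$. If $k=1$, then \eqref{eq:H2} gives $0=\kappa_2-\kappa_1=f(x,\xi)\,\dn^2p_1(x,\xi)$, as required.

Let $k\ge2$. Denote the two integral curves by $z_j(s)$, and the components of $z_2-z_1$ by $\delta x,\delta\xi$. We have
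\[
H_{p_2}-H_{p_1}=-kx_n^{k-1}f\,\partial_{\xi_n}+O(x_n^k).
\]
For $s=O(\varepsilon)$, Gronwall's inequality and \eqref{eq:h} give $z_2-z_1=O(\varepsilon^{2k-1})$. Inserting this in the equations once more, we get
\[
\delta x,\ \delta\xi'=O(\varepsilon^{2k}),\qquad
\delta\xi_n(s)=-kf(x,\xi)\int_0^sh(u)^{k-1}du+o(\varepsilon^{2k-1}).
\]
Moreover $\frac{d}{ds}\delta x_n=\dn^2p_1(x,\xi)\,\delta\xi_n+o(\varepsilon^{2k-1})$. Let $T_j$ be the exit times and $T=2\varepsilon/\kappa$. Then
\begin{equation}\label{eq:dx}
\delta x_n(T_1)=-kf(x,\xi)\,\dn^2p_1(x,\xi)\int_0^T(T-u)h(u)^{k-1}du+o(\varepsilon^{2k}).
\end{equation}
The integral equals $(\kappa/2)^{k-1}T^{2k}(k-1)!\,k!/(2k)!$, a positive multiple of $\varepsilon^{2k}$.

Now we use that the exit points agree. Between the times $T_1$ and $T_2$, the base point of $z_2$ moves by $-\delta x(T_1)=O(\varepsilon^{2k})$. Its tangential velocity is close to $v\neq0$, so $T_2-T_1=O(\varepsilon^{2k})$. Its normal velocity is $O(\varepsilon)$, so $\delta x_n(T_1)=O(\varepsilon^{2k+1})$. By \eqref{eq:dx}, $f(x,\xi)=0$.

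By induction and analyticity, $p_1=p_2$ near $x_0$. The sheets $\Sigma_j$ agree near a common covector, so they agree in every nearby fiber by connectedness.

Finally let $n=3$ and $m=2$. We take $G_{1,x}$ near both glancing directions. The assumption $n\ge4$ was used only to show that $r_2$ is proportional to $r_1$, and to obtain \eqref{eq:null} for the quadratic form $f$. Both statements remain true, because a binary quadratic form is determined up to a factor by two independent zeros. For the second one, apply this fact on the plane $\dn p_1=0$.
\end{proof}

\begin{remark}
Condition {\rm(A2)} cannot be omitted. If $p_1$ is independent of $x'$, then $p_2(x_n,\xi',\xi_n)=p_1(x_n,\xi',-\xi_n)$ has the same local scattering relation. Indeed, its chords traverse the same values of $(x_n,-\xi_n)$ in reverse order, with the same total displacement in $x'$. For $m\ge3$ and under {\rm(A1)}, the only solution of \eqref{eq:ell} is $\ell=-\xi_n$, so there is no boundary germ.
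\end{remark}

\section{Globally hyperbolic spacetimes}\label{sec:gh}

We prove Theorem \ref{thm:gh} in this section. The steps are:
\begin{enumerate}
\item We extend continuation from rays to causal curves.
\item We show that along every causal curve from $\partial M$ to $\partial M$, the boundary germ continues to a boundary germ.
\item We assemble these continuations into one map.
\end{enumerate}

\subsection{Continuation along causal curves}

\begin{lm}\label{lm:causal}
Let $\alpha:[0,1]\to\tM_1$ be a causal curve, and let $\varphi_s$, $0\le s<1$, be a continuation along it. If the image has a limit as $s\to1$, then the continuation extends to $s=1$.
\end{lm}

\begin{proof}
Let $b_1=\alpha(1)$, and let $b_2$ be the limit of the image. Take neighborhoods $U_j$ of $b_j$ as in (C1). All causal relations in this proof refer to them. After discarding an initial part of $\alpha$, we may assume that $\alpha$ and its image lie in $U_1$ and $U_2$. We may also assume that their starting points $a_j$ give compact diamonds $K_j=J^+(a_j)\cap J^-(b_j)$.

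By (C2), the points of $\alpha$ outside $I^+(a_1)$ lie on a single ray from $a_1$. Let $\eta$ be a different ray from $a_1$, so that $\eta$ meets $\alpha$ only at $a_1$. For $r\in[0,1]$, let $u(r)$ be the largest $u$ with $\eta(u)\le\alpha(r)$. Then $\eta(u(r))\not\ll\alpha(r)$. For smaller $u\geq0$ we have $\eta(u)\ll\alpha(r)$, by (C2). Hence $u(r)$ is the only $u\ge0$ satisfying the closed conditions $\eta(u)\le\alpha(r)$ and $\eta(u)\not\ll\alpha(r)$, and so it is continuous in $r$. Let $\beta_r$ follow $\eta$ up to $u(r)$ and then the ray to $\alpha(r)$. This is a continuous family of broken rays, whose segments may be constant.

Let $Z$ be the set of $r\in[0,1)$ such that $\varphi_0$ continues along $\beta_r$ with image in $U_2$ and final germ $\varphi_r$. It contains $0$, and it is open by stability. For $r\in Z$ the image of $\beta_r$ is causal, so it lies in $K_2$.

Let $r\in[0,1]$ be a limit of points of $Z$. By Lemma \ref{lm:limit}, $\varphi_0$ continues along $\beta_r$ with image in $K_2$. By stability, a representative $\psi$ of the final germ also represents $\varphi_{r'}$ for all $r'\in Z$ near $r$. If $r<1$, the identity theorem gives $r\in Z$. So $Z=[0,1)$. Taking $r=1$, the map $\psi$ extends the continuation.
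\end{proof}

\subsection{Curves between boundary points}
Assume the hypotheses of Theorem \ref{thm:gh}. Over a boundary point, the domain of $\cS_j$ lies in the future cone of $T^*\partial M$ for the induced metric. By strict convexity it contains all timelike covectors near the boundary of that cone. Its closed convex hull is therefore the closed cone. So the two cones agree, and Theorem \ref{thm:local} applies at every boundary point. Thus $B=\partial M$.

A causal curve $\alpha$ in $M_1$ with endpoints on $\partial M$ is called \textit{good} if the following hold:
\begin{itemize}
\item the boundary germ at $\alpha(0)$ continues along $\alpha$, with image in $M_2$;
\item whenever $\alpha(s)$ or its image lies on the boundary, $\varphi_s$ is a boundary germ.
\end{itemize}
Constant curves are good, and so are concatenations of good curves. Chords are good by Proposition \ref{pp:chord} and Lemma \ref{lm:nofoci}. By stability, goodness is an open condition among causal curves in $M_1$ with endpoints on $\partial M$.

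\begin{pp}\label{pp:good}
Every causal curve in $M_1$ with endpoints on $\partial M$ is good.
\end{pp}

\begin{proof}
Suppose some such curve is not good. It lies in a compact set $K=J^+(y)\cap\{t\le T\}$. Among the causal curves in $K$ with endpoints on $\partial M$, those that are not good form a compact set. Choose one of them, $\alpha$, with least duration.

The curve $\alpha$ is not constant. It meets $\partial M$ only at its ends, since otherwise it would be a concatenation of two good curves. It is not a ray, since by strict convexity it would then be a chord.

\textbf{Step (1): $\alpha$ is a limit of good curves.} Choose $a>0$ such that $\alpha|_{[a,1]}$ is not a ray, and let $O\subset\tM_1$ be a thin neighborhood of this arc. By (C2), $\alpha(a)\ll\alpha(1)$ in $O$. As the boundary is timelike, there is also a timelike curve in $O$ from $\alpha(a)$ to a boundary point slightly earlier than $\alpha(1)$. Follow $\alpha$ up to $a$, then follow this curve, and stop when it first meets $\partial M$.

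The resulting curve lies in $K$ and has smaller duration than $\alpha$, so it is good. As $O$ shrinks, its endpoint tends to $\alpha(1)$, and the curve tends to $\alpha$.

\textbf{Step (2): the boundary germ continues along $\alpha$.} Put $E=K\cap\partial M$. The images of the good curves from Step (1) lie in the compact set $K'=J^+(E)\cap J^-(E)\subset M_2$. By stability, the image of a continuation along an initial part of $\alpha$ is a causal curve in $K'$. It has finite length, and hence an endpoint. Lemma \ref{lm:causal} now gives a continuation $\varphi_s$ along all of $\alpha$, with image in $M_2$. By Lemma \ref{lm:bgerm}, $\varphi_1$ is a boundary germ.

\textbf{Step (3): the image stays in the interior.} Since $\alpha$ is not good, its image must meet $\partial M_2$ at some $s\in(0,1)$. There is a first such $s$, because $\varphi_0$ maps interior points to interior points.

Suppose $\alpha|_{[0,s]}$ is a ray. Then its image is a chord of $M_2$. Proposition \ref{pp:chord}, applied to $\varphi_0^{-1}$, gives $\alpha(s)\in\partial M$. This is false.

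So $\alpha|_{[a,s]}$ is not a ray for some $a\in(0,s)$. By (C2), $\alpha(a)\ll\alpha(s)$ in a thin neighborhood $O\subset M_1^\circ$ of this arc. As $\partial M_2$ is timelike, there is a past pointing timelike curve from $\alpha(s)$ whose image under $\varphi_s$ leaves $M_2$ at once. Choose $x$ on it so close to $\alpha(s)$ that
\[
\alpha(a)\ll x\ll\alpha(s)\ \text{ in }O,\qquad\varphi_s(x)\notin M_2 .
\]
Replace $\alpha|_{[a,s]}$ by a timelike curve in $O$ through $x$. Then shorten the part after $x$ as in Step (1). The new curve lies in $K$ and has smaller duration than $\alpha$, so it is good. But if $O$ is thin enough, stability shows that its image passes through $\varphi_s(x)\notin M_2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gh}]
Let $x\in D_1$. Choose a causal curve $\alpha$ from $\partial M$ to $x$, and a causal curve $\beta$ from $x$ to $\partial M$. Their concatenation is good, so it defines a germ $\varphi_x$ at $x$, with $\varphi_x(x)\in D_2$. This germ is the continuation of a boundary germ along $\alpha$, so it does not depend on $\beta$. It is also the continuation of a boundary germ backward along $\beta$, so it does not depend on $\alpha$.

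By (C3), and since the boundary is timelike, we may take $\alpha$ and $\beta$ timelike. Modifying them in a small neighborhood of $x$, we obtain such curves for all nearby points of $M_1$. Hence $D_1$ is open, and a representative of $\varphi_x$ represents the germs at all nearby points. Thus $\varphi(x)=\varphi_x(x)$ is an analytic conformal local diffeomorphism $D_1\to D_2$. It preserves the time orientation and fixes $\partial M$.

Exchanging the two spacetimes gives a map $D_2\to D_1$. Along the image of a good curve it is given by the inverse germs, so it is the inverse of $\varphi$.
\end{proof}

\section{Non-trapping ray structures}\label{sec:nt}

Assume the hypotheses of Theorem \ref{thm:nt}. Then $B\neq\emptyset$ by Theorem \ref{thm:local}. By non-trapping, Lemma \ref{lm:limit} applies with $K=M_2$. We first treat rays that are tangent to the boundary, and then show that the continuation does not depend on the direction.

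\subsection{Maximal rays}
Let $\gamma:[a,b]\to M_1$ be a maximal ray. By analyticity its extension to $\tM_1$ meets $\partial M$ at isolated times, since otherwise it would never leave $\partial M$. Let $a=s_0<\dots<s_N=b$ be these times in $[a,b]$, where $N=0$ is allowed. For small $\delta>0$, the extension lies outside $M_1$ on $[a-\delta,a)$ and on $(b,b+\delta]$.

\begin{lm}\label{lm:max}
If some $\gamma(s_i)$ lies in $B$, there is a unique continuation along $\gamma$ that is a boundary germ at every $s_i$. It maps the other points of $\gamma$ into $M_2^\circ$.
\end{lm}

\begin{proof}
Say that $i<k$ are \textit{linked} if $\gamma|_{[s_i,s_k]}$ is a uniform limit of chords. Suppose they are linked and one of the two endpoints is in $B$. By Proposition \ref{pp:chord} and Lemmas \ref{lm:limit} and \ref{lm:bgerm}, the boundary germ there continues along this arc, with image in $M_2$, to a boundary germ at the other end.

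We claim that each $i<N$ is linked to a larger index. The flow map from an open subset of $\Omega_1|_{\partial M}\times\R$ to $\Omega_1$ is critical exactly at the glancing directions. By Sard's theorem, the directions whose rays meet $\partial M$ only transversally are dense. Choose such rays $\gamma_l\to\gamma$ with $\gamma_l(s_i)\notin M_1$. Fix $c\in(s_i,s_{i+1})$. For large $l$ we have $\gamma_l(c)\in M_1^\circ$ and $\gamma_l(b+\delta)\notin M_1$. So $\gamma_l$ contains a chord through $\gamma_l(c)$. Along a subsequence, its end times converge to $s_i$ and to some $s_k>s_i$. This proves the claim. In the same way, each $i>0$ is linked to a smaller index.

Every index is thus joined to $0$ by a monotone chain of links. Hence $\gamma(s_0)\in B$, and for each $i$ the boundary germ at $\gamma(s_0)$ continues along $\gamma|_{[s_0,s_i]}$ to a boundary germ. By uniqueness, all these continuations are restrictions of the one for $i=N$.

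The image is a ray in $M_2$ starting in $B$. Apply what we have proved to the maximal ray of $M_2$ containing it and to the inverse germs. It follows that the image meets the boundary only where $\gamma$ does.
\end{proof}

\subsection{Construction of the equivalence}
Let $x\in M_1$ and $\omega\in\Omega_{1,x}$. If the maximal ray through $\omega$ meets $B$, let $\Phi(x,\omega)$ be the germ at $x$ given by Lemma \ref{lm:max}.

\begin{pp}\label{pp:fiber}
The domain of $\Phi$ is open, and locally in $(x,\omega)$ the germs $\Phi(x,\omega)$ are represented by one map. If $\Phi(x,\cdot)$ is defined at one direction, then it is defined and constant on $\Omega_{1,x}$.
\end{pp}

\begin{proof}
Let $\gamma$ be the maximal ray through $\omega$. Maximal rays through nearby directions are subarcs of curves close to $\gamma|_{[a-\delta,b+\delta]}$. They meet $\partial M$ only near the times $s_i$, where the continuation is represented by boundary germs. The first statement follows from stability.

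Fix $\varphi=\Phi(x,\omega_0)$, and let $Z$ be the open set of $\omega\in\Omega_{1,x}$ with $\Phi(x,\omega)=\varphi$. Let $\omega_l\in Z$ converge to $\omega$. The forward exit times of $\omega_l$ are bounded. Along a subsequence they converge to a time $s$ at which the maximal ray of $\omega$ meets $\partial M$. Along the ray of each $\omega_l$, the germ $\varphi$ continues to a boundary germ, with image in $M_2$. By Lemmas \ref{lm:limit} and \ref{lm:bgerm}, the same holds along the ray of $\omega$ up to time $s$. So $\omega\in Z$. Since $\Omega_{1,x}$ is connected, $Z=\Omega_{1,x}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nt}]
Let $U$ be the set of $x\in M_1$ at which $\Phi(x,\cdot)$ is defined. It contains $B$. By Proposition \ref{pp:fiber}, it contains every ray in $M_1$ that it meets.

Call two points related if they are joined in $M_1$ by finitely many ray segments, followed in either sense. The classes of this relation are open. Near an interior point, (R1) gives $n$ local sections of $\Omega_1$ with independent velocities. Moving successively along their rays covers a neighborhood, by the inverse function theorem. Near a boundary point, a family of transversal rays joins all points to a small neighborhood of an interior point. Since $M_1$ is connected, there is only one class, and $U=M_1$.

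By Proposition \ref{pp:fiber}, the germs $\Phi(x,\cdot)$ are the germs of a single analytic map $\varphi:M_1\to M_2$. It is locally an equivalence and fixes $\partial M$. Exchanging the two manifolds gives a map $M_2\to M_1$. Along the image of a maximal ray it is given by the inverse germs, so it is the inverse of $\varphi$.
\end{proof}

\begin{example}\label{ex:foci}
The condition on foci is needed. Consider $\R\times S^{n-1}$ with the metric $-dt^2+g_{S^{n-1}}$ and $n\geq4$. Deform $\{t=0\}$ to an analytic hypersurface $Y\subset\{|t|<1\}$ with a pocket, so that the region above $Y$ is strictly null-convex at some timelike point of $Y$. For $j=1,2$, let $M_j$ be the compact region between $Y$ and $\{t=2\pi j\}$, and identify the upper boundaries by translation. Both manifolds are non-trapping. The geodesic flow of the sphere has period $2\pi$, so $\cS_1=\cS_2$. An equivalence fixing $Y$ would be the inclusion near $Y$ by Lemma \ref{lm:bgerm}, hence everywhere. But the inclusion is not onto.
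\end{example}

\appendix
\section{Polynomial lemmas}\label{sec:alg}

\begin{lm}\label{lm:alg}
Let $p$ be a form of degree $m\ge2$ in $(\xi',\xi_n)$ whose coefficient of $\xi_n^m$ is non-zero. Let $\Delta$ be its discriminant in $\xi_n$. Put $R=\C[\xi']$, $I=(p,\dn p)$ and $A=\C[\xi]/I$.
\begin{itemize}
\item[(a)] If $\Delta$ is irreducible, then $I\cap R=(\Delta)$, and $A$ is a domain that is finite over $R/(\Delta)$ and has the same fraction field.
\item[(b)] Suppose $\Delta$ is irreducible. Let $G$ be a set of real common zeros of $p$ and $\dn p$ that projects onto a piece of a hypersurface in $\R^{n-1}$. Then every polynomial vanishing on $G$ lies in $I$.
\item[(c)] If $n\ge4$ and {\rm(A1)} holds, then $\Delta$ is irreducible and $A$ is integrally closed.
\end{itemize}
\end{lm}

\begin{proof}
(a) The ring $\C[\xi]/(p)$ is free of rank $m$ over $R$. Multiplication by $\dn p$ on it has cokernel $A$, and its determinant is a non-zero constant times $\Delta$. So the $R$-module $A$ is annihilated by $\Delta$ and has a free resolution of length one. By the Auslander--Buchsbaum formula its associated primes have height at most one, so the only one is $(\Delta)$. Hence $A$ embeds in its localization at $(\Delta)$. The length of this localization over the discrete valuation ring $R_{(\Delta)}$ is the order of the determinant, which is one. So it is the residue field, that is, the fraction field of $R/(\Delta)$.

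(b) Let $f$ vanish on $G$. By (a), $u_0f-u_1\in I$ for some $u_0,u_1\in R$ with $\Delta\nmid u_0$. Then $u_1$ and $\Delta$ both vanish on a real hypersurface. The common zeros of two coprime polynomials have codimension at least two, so $\Delta$ divides $u_1$. Thus $u_0f\in I$, and $f\in I$ because $I$ is prime.

(c) By (A1), the ideal $I$ defines a smooth complete intersection of positive dimension in projective space. Such a variety is irreducible, and its coordinate ring $A$ is an integrally closed domain \cite[Exercise II.8.4]{Har77}. Its projection $\{\Delta=0\}$ is then irreducible. As $\Delta$ has no repeated factor, it is irreducible.
\end{proof}

\begin{lm}\label{lm:generic}
For $m\ge3$ and $n\ge4$, almost every real $1$-jet of $p$ at $x_0$ is admissible.
\end{lm}

\begin{proof}
Both parts of (A1) are Zariski open, so it suffices to satisfy each separately. The form $\xi_n^m-m\xi_1^{m-1}\xi_n+\xi_2^m$ has discriminant $c_1\xi_1^{m(m-1)}+c_2\xi_2^{m(m-1)}$ with $c_1c_2\neq0$, which has no repeated factor. If $p$ defines a smooth projective hypersurface, its partial derivatives have no common zero on it. By Bertini's theorem the second part then holds for a general $\nu$, and we may change coordinates accordingly.

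Now fix $p(x_0,\cdot)$ satisfying (A1), with $x_0=0$. Since $n\ge4$, the forms $p,\dn p,\dn^2p$ have a common zero $\zeta\ne0$. It is not a multiple of $\nu$, and $\partial_{\xi_i}p(\zeta)\neq0$ for some $i<n$. Choose a complex form $f$ of degree $m$ with $f(\zeta)=0$ and $\dn f(\zeta)\neq0$. By \eqref{eq:H2}, adding $x_if$ to $p$ changes $H_p^2x_n(x_0,\zeta)$ by $\partial_{\xi_i}p(\zeta)\,\dn f(\zeta)\neq0$. So $H_p^2x_n(x_0,\zeta)$ is a non-zero complex linear function of $\partial_{x'}p(x_0,\cdot)$. It is therefore non-zero for almost all real values of these derivatives.
\end{proof}

\begin{lm}\label{lm:hyp}
Let $p$ be an analytic symbol of order $m\ge2$ in dimension $n\geq3$, strictly hyperbolic with respect to a continuous covector field $\theta$. Let $C_x$ be the component of $\{p(x,\cdot)\ne0\}$ containing $\theta(x)$. Then $\Sigma_x=\partial C_x\setminus0$ defines a ray structure of type {\rm(a)}.
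\end{lm}

\begin{proof}
For $\xi\notin\R\theta$, the roots of $s\mapsto p(\xi+s\theta)$ are real and simple, and $\Sigma$ is the graph of the largest one. So $\Sigma$ is open and closed in $\{p=0\}\setminus0$, and $\partial_\xi p\ne0$ on it. By \cite{Gar59}, the cone $C_x$ is convex and $p$ has only real roots on every line meeting $C_x$. Moreover, $p$ vanishes to order $m$ along any line through $0$ in $\overline{C_x}$, so there is no such line.

Let $\xi\in\Sigma_x$ and $w\in T_\xi\Sigma_x\setminus\R\xi$. The polynomial $s\mapsto p(\xi+sw)$ is not zero, since otherwise $\overline{C_x}$ would contain a plane. Suppose it vanishes to order at least three at $0$. Then $p$ has at least three roots near $\xi$ on the line $\xi+\epsilon\theta+\R w$, for small $\epsilon>0$. They are real, so they lie on $\Sigma_x$. But a line through $C_x$ meets $\Sigma_x$ at most twice, and transversally. Hence $\partial_\xi^2p(w,w)\neq0$.
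\end{proof}

\end{document}
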